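\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{
\newenvironment{rep#1}[1]{
 \def\rep@title{#2 \ref{##1}}
 \begin{rep@theorem}}
 {\end{rep@theorem}}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newreptheorem{theorem}{Theorem}

\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
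\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{Enriched $\infty$-categories and redshift for secondary $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Secondary $K$-theory is the $K$-theory of smooth and proper enriched $\infty$-categories. It was introduced as an algebraic counterpart of elliptic cohomology, and it is expected to raise chromatic height by two. We prove that if $R$ is a commutative ring spectrum of height $n\geq 0$, then the nonconnective secondary $K$-theory of $R$ has height exactly $n+2$, and the original connective version has height at least $n+2$.

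We deduce this from a redshift theorem for enriched categories themselves. If a rigid stable $\infty$-category has a fiber functor to modules over a Lubin-Tate theory of height $n$, then the dualizable motives of categories enriched in it have a fiber functor of height $n+1$. This statement can be iterated indefinitely.
\end{abstract}

\tableofcontents

\section{Introduction}\label{S1}
\noindent An enriched $\infty$-category is most easily studied through its presheaves. Berman showed that these form a dualizable module over the enriching $\infty$-category, dual to the copresheaves (\cite{Berman} Theorem 1.7). He conjectured that this module, with its representable objects marked, determines the enriched category, and Reutter-Zetto \cite{RZ} have since proved that it does. The first application Berman names for this theory is to secondary and iterated algebraic $K$-theory. This paper is about the basic question of that subject.

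Let $R$ be a commutative ring spectrum. A category enriched in $R$-modules is \emph{saturated}, or smooth and proper, if the unit and counit of the duality between presheaves and copresheaves preserve compact objects. Saturated categories are a categorification of perfect complexes. To\"en-Vezzosi \cite{TV} introduced their $K$-theory, the \emph{secondary $K$-theory} $K^{(2)}(R)$. Hoyois-Scherotzke-Sibilla \cite{HSS} defined a nonconnective version $\KK^{(2)}(R)$ using the motives of saturated categories, and constructed ring maps
$$K^{(2)}(R)\longrightarrow\KK^{(2)}(R)\longleftarrow K(K(R)).$$

The motivation comes from chromatic homotopy theory. Numbers give rise to a cohomology theory of height $0$, and vector spaces to one of height $1$. Linear categories should then give rise to one of height $2$, like elliptic cohomology. Fix a prime $p$, and recall that the \emph{height} of a commutative ring spectrum is the largest $n$ at which its $T(n)$-localization is nonzero. The expectation, which is discussed in \cite{TV}, \cite{HSS}, and \cite{MGS}, can be stated as follows.

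\begin{conjecture}\label{Conj}
Secondary $K$-theory raises height by two.
\end{conjecture}

\noindent The corresponding statement for $K(K(R))$ is known. Indeed $K$-theory raises the height of a commutative ring spectrum by exactly one, as Ausoni-Rognes \cite{AR} predicted; see \cite{CMNN}, \cite{LMMT}, \cite{Yuan}, and \cite{BSY}. This bounds the height of $\KK^{(2)}(R)$ from above.

It gives no bound from below. The ring $K(K(R))$ only accounts for the motives built from the unit object, and the other motives could make the top height vanish. Ramzi \cite{Noshift} has shown that enlarging a rigid tensor category can have exactly this effect. The secondary Chern character of \cite{HSS} does not help either, since its target is rational whenever $R$ is. To our knowledge the conjecture has been open even for $R=\mathbb{C}$. We prove:

\begin{theorem}\label{ThmDouble}
Let $R$ be a commutative ring spectrum of height $n$, where $0\leq n<\infty$. There are maps of commutative ring spectra
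$$K^{(2)}(R)\to\KK^{(2)}(R)\to E_{n+2}(L),$$
where $E_{n+2}(L)$ is a Lubin-Tate theory of height $n+2$. The height of $\KK^{(2)}(R)$ is exactly $n+2$, and the height of $K^{(2)}(R)$ is at least $n+2$.
\end{theorem}

\noindent For example, a local system of smooth and proper complex dg categories on a space $X$ has a characteristic class in $E_2(L)^0(X)$. This class is additive in semiorthogonal decompositions and multiplicative in tensor products. Since $E_2(L)$ is the elliptic cohomology theory attached to the universal deformation of a supersingular curve, this is a link of the kind that To\"en and Vezzosi were seeking.

Theorem \ref{ThmDouble} follows from a statement one categorical level higher. By a \emph{2-ring} we mean a small, idempotent complete, stably symmetric monoidal $\infty$-category $\V$ in which every object is dualizable. A \emph{fiber functor of height $n$} is an exact symmetric monoidal functor $\V\to\Perf(E_n(L))$, for some algebraically closed field $L$. Let $\Mot(\V)$ denote the localizing motives of categories enriched in $\Ind(\V)$. Its dualizable objects form a new 2-ring $\Mot(\V)^\dbl$, in which the unit has endomorphism ring $K(\V)$. Our main theorem is:

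\begin{theorem}[Categorical redshift]\label{ThmMain}
If a 2-ring $\V$ has a fiber functor of height $n\geq 0$, then $\Mot(\V)^\dbl$ has a fiber functor of height $n+1$.
\end{theorem}

\noindent On endomorphisms of the unit, this is a ring map $K(\V)\to E_{n+1}(L)$, which is the usual form of redshift. The theorem says that some such map extends to a cohomology theory for enriched categories, with finite generation, duality, and a K\"unneth formula:

\begin{corollary}\label{CorKunneth}
If $T(n)\otimes R\neq 0$, there is a symmetric monoidal functor from saturated $R$-linear categories to $\Perf(E_{n+1}(L))$ which takes exact sequences to cofiber sequences. For $R=\mathbb{C}$ and a smooth projective variety $X$, its value on $\Perf(X)$ is the cochain spectrum $E_1(L)^{X(\mathbb{C})}$.
\end{corollary}

\noindent The conclusion of Theorem \ref{ThmMain} has the same form as its hypothesis, so we may enrich again. Define
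$$\V_1=\V,\qquad\V_{m+1}=\Mot(\V_m)^\dbl,\qquad K^{[m]}(\V)=K(\V_m).$$
The \emph{height} of a 2-ring is the height of the endomorphism ring of its unit.

\begin{theorem}\label{ThmIter}
Suppose $\V$ has height $n$ and has a fiber functor of height $n$. Then $K^{[m]}(\V)$ has height exactly $n+m$ for every $m\geq 1$.
\end{theorem}

\noindent This applies to $\Perf(R)$ for every $R$ of height $n$. It also applies, with $n=0$ and at every prime, to the perfect complexes on any quasicompact quasiseparated scheme with a point of characteristic zero. By \cite{Noshift}, the fiber functor cannot be omitted from the hypotheses.

\subsection{Methods}\label{S11}
\noindent The standard invariant of enriched categories with a K\"unneth formula is topological Hochschild homology. If $B$ is a commutative ring spectrum with an action of the circle, THH induces a symmetric monoidal functor
$$\Mot(B)\to\W=\Mod_B(\Sp^{BS^1}).$$
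Following Yuan \cite{Yuan}, we take $B=(\tau_{\geq 0}E_{n+1})^{tC_p}$. This ring has height $n$, while its fixed point ring $\Lambda=B^{hS^1}$ is nonzero at height $n+1$. There are three obstacles.

First, every object of $\W$ is $T(n+1)$-acyclic, because colimits are computed on underlying $B$-modules. Efimov's rigidity theorem \cite{Efimov} lets us replace $\W$ by ind-objects of $\W$. There the unit is compact with endomorphism ring $\Lambda$, so it survives $T(n+1)$-localization.

Second, the resulting $\infty$-category is very large. It might contain dualizable objects of the kind that destroy redshift in \cite{Noshift}. We prove that all of its dualizable objects are generated by the unit. The argument is a version of the fact that a Banach space whose identity is a compact operator has finite dimension. We call $\infty$-categories with this property \emph{Fredholm}.

Third, this only treats categories over the special ring $B$, which is not known to receive maps from many other rings. We show that the existence of a symmetric monoidal invariant with Fredholm target \emph{ascends} along $T(n)$-localizations and along ind-finite \'etale extensions. Three such steps lead from $B$ to an algebra over a Lubin-Tate theory of height $n$. The chromatic Nullstellensatz \cite{BSY} then accounts for all commutative ring spectra of height $n$.

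The ascent is by restriction of scalars, which does not preserve saturated categories. For this reason we work with all enriched categories, and pass to dualizable objects only at the end.

\subsection{What not to expect from this paper}\label{S12}
\noindent We leave the following questions open.
\begin{enumerate}
\item We prove no upper bound for the height of the connective theory $K^{(2)}(R)$. We do not know that it receives a ring map from $K(K(R))$.
\item We do not treat rings with $R\otimes\mathbb{Q}=0$. For $R=\mathbb{F}_p$, a fiber functor of height $0$ on dualizable motives is already provided by \cite{BM} and \cite{AMN}. For $R=\mathbb{F}_\ell$ with $\ell\neq p$, we would expect one of height $1$, but our methods do not produce it.
\item Our fiber functors depend on choices, and we do not claim that they are conservative. Nor do we prove a K\"unneth formula for $T(n+1)$-local $K$-theory itself.
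\item For $m\geq 3$, we do not compare $K^{[m]}$ with $K$-theories built directly from higher categories, as in \cite{Matsukawa}.
\end{enumerate}

\subsection{Summary}\label{S13}
\noindent Section \ref{S2} states the results we need from chromatic homotopy theory and the theory of motives, and draws some consequences of rigidity. Section \ref{S3} is about Fredholm $\infty$-categories and does not mention $K$-theory. In Section \ref{S4} we construct the invariant over $B$ and prove the ascent results. The theorems above are deduced in Section \ref{S5}.

A reader who wants only the outline should read Definitions \ref{DefFred} and \ref{DefReal}, the statement of Theorem \ref{ThmReal}, and Section \ref{S5}.

\subsection{Acknowledgments}\label{S14}
\noindent The ring $B$ with its circle action, and the route from $B$ to Lubin-Tate theory through a strict henselization, are due to Yuan \cite{Yuan}, who uses them for ordinary $K$-theory. The refinement of THH by rigidity is due to Efimov and Scholze; see \cite{Efimov} and \cite{MW}. As we understand it, they have also proposed in lectures to extract from it a $p$-adic cohomology of smooth and proper categories in characteristic zero. The case $n=0$ of Corollary \ref{CorKunneth} should be regarded as a form of that idea.

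The closest published precedent for Theorem \ref{ThmMain} is the K\"unneth theorem of Blumberg-Mandell \cite{BM}, as reproved by Antieau-Mathew-Nikolaus \cite{AMN} by showing that dualizable modules with circle action are perfect. The term `Fredholm' is borrowed from Clausen-Scholze \cite{CS}, and the compactness argument behind it goes back to Cartan-Serre and Kiehl. Forms of purity related to Proposition \ref{PropPurity} appear in \cite{BenMoshe} and \cite{Jin}.

\subsection{Notation}\label{S15}
\noindent We cite Higher Algebra \cite{HA} as HA, and we use these conventions:
\begin{enumerate}
\item Commutative means $\mathbb{E}_\infty$, and $K$ is nonconnective $K$-theory.
\item A \emph{tensor $\infty$-category} is a commutative algebra in presentable stable $\infty$-categories. A \emph{tensor functor} is a symmetric monoidal functor which preserves colimits.
\item We write $\map$ for mapping spectra, $\one$ for the unit, and $\Gamma(X)=\map(\one,X)$. An object is \emph{cellular} if it lies in the localizing subcategory generated by $\one$.
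\item A ring spectrum is \emph{even periodic} if its odd homotopy groups vanish and it has a unit of degree $2$. We write $X/a$ for the cofiber of multiplication by $a$.
\end{enumerate}

\section{Preliminaries}\label{S2}
\noindent Sections \ref{S21} and \ref{S22} collect known results on heights and on motives. In Section \ref{S23} we recall the rigidity theorem and combine it with purity.

\subsection{Heights}\label{S21}
\noindent For each $h\geq 1$, choose a finite $p$-local spectrum $X$ of type $h$ with a $v_h$-self map. Let $F(h)=X\otimes X^\vee$, which is self-dual, and let $v$ be the self map induced from the first factor. Set $T(h)=F(h)[v^{-1}]$ and $T(0)=\mathbb{Q}$.

If $k$ is algebraically closed of characteristic $p$, then $E_h(k)$ is the Lubin-Tate theory of a formal group of height $h$ over $k$. If $k$ is algebraically closed of characteristic zero, then $E_0(k)=k[u^{\pm 1}]$ with $|u|=2$.

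\begin{remark}\label{RmkLT}
We use the following standard facts about $E=E_h(k)$ for $h\geq 1$. Let $s$ be a coordinate on its formal group over $\pi_0E$, let $u_i$ be the coefficient of $s^{p^i}$ in $[p](s)$, and let $I_j=(u_0,\ldots,u_{j-1})$.
\begin{itemize}
\item The ring $\pi_0E$ is $W(k)[[u_1,\ldots,u_{h-1}]]$, we have $u_0=p$, and $u_h$ is a unit. For $j\leq h$, the series $[p](s)$ has leading term $u_js^{p^j}$ modulo $I_j$.
\item For $j\leq h$, the $T(j)$-localization of an $E$-module $N$ is $N[u_j^{-1}]^\wedge_{I_j}$. It agrees with localization at the $j$th Morava $K$-theory.
\item The spectrum $F(h)\otimes E$ is nonzero, and $v$ acts invertibly on it.
\end{itemize}
\end{remark}

\begin{theorem}[Purity, \cite{LMMT} and \cite{CMNN}]\label{ThmPurity}
Let $h\geq 1$, and let $A\to A'$ be a map of associative ring spectra, assumed $p$-local if $h=1$. If it is a $T(h-1)\oplus T(h)$-equivalence, then $K(A)\to K(A')$ is a $T(h)$-equivalence.
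\end{theorem}

\begin{corollary}\label{CorUpper}
If a 2-ring $\V$ has height at most $n$, where $n\geq 0$, then $K(\V)$ has height at most $n+1$.
\end{corollary}

\begin{proof}
$K(\V)$ is an algebra over $K(\Gamma(\one))$, which is $T(h)$-acyclic for $h\geq n+2$ by purity.
\end{proof}

\begin{theorem}[Nullstellensatz, \cite{BSY}]\label{ThmNS}
If $R$ is a commutative ring spectrum with $T(n)\otimes R\neq 0$, where $n\geq 0$, there is a map of commutative ring spectra $R\to E_n(L)$ for some algebraically closed field $L$.
\end{theorem}

\noindent The next statement combines the universal property of Lubin-Tate theory (\cite{Ell} 5.0.2) with Lazard's theorem that formal groups of equal height over a separably closed field are isomorphic.

\begin{theorem}\label{ThmLT}
Let $n\geq 1$, and let $A$ be an even periodic commutative ring spectrum which is local for the $n$th Morava $K$-theory. Suppose $\pi_0A/(p,v_1,\ldots,v_{n-1})$ is a separably closed field containing an algebraically closed field $k$. Then there is a map of commutative ring spectra $E_n(k)\to A$.
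\end{theorem}

\subsection{Motives of enriched categories}\label{S22}
\noindent For a 2-ring $\V$, let $\Cat_\V$ be the symmetric monoidal $\infty$-category of $\V$-modules in small idempotent complete stable $\infty$-categories. Ind-completion identifies its objects with the presheaf modules of $\Ind(\V)$-enriched categories, so these are enriched categories up to Morita equivalence. The saturated ones are the dualizable objects of $\Cat_\V$. A sequence in $\Cat_\V$ is \emph{exact} if the underlying stable $\infty$-categories form a Verdier sequence up to idempotent completion.

We write $\Cat_R$ when $\V=\Perf(R)$. Every object of $\Cat_R$ is the filtered colimit of its thick subcategories on one generator, and each of these is $\Perf(A)$ for an associative $R$-algebra $A$.

\begin{definition}
A \emph{monoidal invariant} over $\V$ is a symmetric monoidal functor $H:\Cat_\V\to\N$ to a tensor $\infty$-category which preserves zero objects and filtered colimits, and takes exact sequences to cofiber sequences. We abbreviate $H(\Perf(A))$ to $H(A)$.
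\end{definition}

\noindent Such an $H$ preserves finite products, and takes a direct sum of functors to the sum of the induced maps. Base change along a map of 2-rings $\V\to\V'$ is symmetric monoidal and preserves filtered colimits and exact sequences. Hence a monoidal invariant over $\V'$ induces one over $\V$.

\begin{theorem}[\cite{BGT}; \cite{HSS} Section 5]\label{ThmMot}
There is a monoidal invariant $U:\Cat_\V\to\Mot(\V)$ through which every monoidal invariant factors by a tensor functor. Its image generates $\Mot(\V)$ as a localizing subcategory, the unit of $\Mot(\V)$ is compact, and $\Gamma(U(\C))\cong K(\C)$.
\end{theorem}

\noindent In particular, dualizable motives are compact, so $\Mot(\V)^\dbl$ is a 2-ring.

\begin{definition}[\cite{HSS} Section 6]\label{DefK2}
$K^{(2)}(R)$ is the Waldhausen $K$-theory of the saturated objects of $\Cat_R$, with fully faithful functors as cofibrations. If $\Mot^{\mathrm{sat}}(R)\subseteq\Mot(R)^\dbl$ is the thick subcategory generated by their motives, then $\KK^{(2)}(R)=K(\Mot^{\mathrm{sat}}(R))$.
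\end{definition}

\begin{example}\label{ExTHH}
For a commutative ring spectrum $B$, topological Hochschild homology is a monoidal invariant $\Cat_B\to\Mod_{\THH(B)}(\Sp^{BS^1})$; see \cite{AMN} Section 3. Suppose $B$ has an action of $S^1$. As $\THH(B)$ is the free commutative ring with $S^1$-action on $B$ (\cite{NS} IV.2.2), the identity extends to an equivariant map $\THH(B)\to B$. Base change along this map gives a monoidal invariant
$$\Cat_B\to\Mod_B(\Sp^{BS^1}).$$
\end{example}

\subsection{Rigidity}\label{S23}
\noindent A map $X\to X'$ in a symmetric monoidal $\infty$-category is \emph{trace class} if it is a composite
$$X\xrightarrow{X\otimes c}X\otimes Y\otimes X'\xrightarrow{\epsilon\otimes X'}X'$$
for some $c:\one\to Y\otimes X'$ and $\epsilon:X\otimes Y\to\one$. In this case, restriction along the map factors, naturally in $Z$, as
\begin{equation}\label{EqTrace}
\map(X',Z)\to\Gamma(Y\otimes Z)\to\map(X,Z).
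\end{equation}
A tensor $\infty$-category is \emph{rigid} if its unit is compact and it is generated under colimits by colimits of sequences $X_0\to X_1\to\cdots$ of trace class maps. This agrees with the definition of Gaitsgory-Rozenblyum by \cite{LocRig}.

\begin{theorem}[Efimov \cite{Efimov}]\label{ThmRigid}
$\Mot(\V)$ is rigid for every 2-ring $\V$.
\end{theorem}

\noindent We only use rigidity through the following well-known lemma.

\begin{lemma}\label{LemRigid}
Let $\M$ be a rigid tensor $\infty$-category.
\begin{enumerate}
\item If $Z\in\M$ and $\Gamma(Y\otimes Z)=0$ for all $Y\in\M$, then $Z=0$.
\item If there is a tensor functor $\M\to\W$, then there is a tensor functor $\M\to\Ind(\W_0)$ for some small, full, stable, symmetric monoidal subcategory $\W_0\subseteq\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a set of generators $X=\colim X_j$ with trace class transition maps. In (1), the tower $\map(X_j,Z)$ has null transition maps by (\ref{EqTrace}). So $\map(X,Z)=0$ for every generator, and $Z=0$.

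For (2), let $\M_0\subseteq\M$ be a small, full, stable, symmetric monoidal subcategory containing all the $X_j$, and let $C:\Ind(\M_0)\to\M$ be the colimit functor, which is a tensor functor. Given any sequence $(X_j)$ in $\M_0$ whose maps are trace class in $\M$, write $X$ for its colimit in $\M$ and $\widehat{X}$ for its colimit in $\Ind(\M_0)$. For an ind-object $Z=(Z_a)$, the map $\map(\widehat{X},Z)\to\map(X,CZ)$ is the limit over $j$ of the maps
$$\colim_a\map(X_j,Z_a)\to\map(X_j,\colim_aZ_a).$$
It is an equivalence, because the middle term of (\ref{EqTrace}) preserves colimits in $Z$.

Since such objects $X$ generate, $C$ has a left adjoint, and this left adjoint takes $X$ to $\widehat{X}$. It is oplax symmetric monoidal. It preserves the unit, since $\one$ is compact. It also preserves tensor products of generators, since a tensor product of trace class maps is trace class. Hence it is a tensor functor. Compose it with $\Ind(\M_0)\to\Ind(\W_0)$, for any $\W_0$ containing the image of $\M_0$.
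\end{proof}

\begin{proposition}[Purity for motives]\label{PropPurity}
Let $R$ be a $p$-local commutative ring spectrum and $h\geq 1$. If a map $A\to A'$ of associative $R$-algebras is a $T(h-1)\oplus T(h)$-equivalence, then $T(h)\otimes U(A)\to T(h)\otimes U(A')$ is an equivalence in $\Mot(R)$.
\end{proposition}

\begin{proof}
Let $Z$ be the cofiber of this map. For any $R$-algebra $D$, compactness of the unit gives
$$\Gamma(U(D)\otimes Z)\cong T(h)\otimes\mathrm{cofib}\big(K(D\otimes_RA)\to K(D\otimes_RA')\big).$$
The map $D\otimes_RA\to D\otimes_RA'$ is again a $T(h-1)\oplus T(h)$-equivalence, so this spectrum vanishes by Theorem \ref{ThmPurity}. The motives $U(D)$ generate, so $\Gamma(Y\otimes Z)=0$ for all $Y$. By Theorem \ref{ThmRigid} and Lemma \ref{LemRigid}(1), $Z=0$.
\end{proof}

\section{Fredholm categories}\label{S3}
\noindent Fix $h\geq 1$, and write $F=F(h)$ and $T=T(h)$. This section studies the $\infty$-categories in which our invariants will take values.

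\begin{definition}\label{DefFred}
A tensor $\infty$-category $\N$ is \emph{Fredholm of height $h$} if:
\begin{enumerate}
\item $\N\neq 0$, the functor $F\otimes-$ is conservative on $\N$, and $v$ acts invertibly on $F\otimes\one$;
\item $\N$ is compactly generated, $F\otimes\one$ is compact, and the tensor product of two compact objects is compact;
\item every object which is both compact and dualizable is cellular.
\end{enumerate}
\end{definition}

\noindent The unit is not assumed compact. By (1), $T\otimes-\cong F\otimes-$ is conservative on $\N$. Note also that in any tensor $\infty$-category, the dual of a compact dualizable object $P$ is compact, since it is a retract of $P^\vee\otimes P\otimes P^\vee$.

We construct examples in Section \ref{S31}. In Section \ref{S32} we show that $\N^\dbl$ has a fiber functor of height $h$, and in Section \ref{S33} that the Fredholm property passes to certain $\infty$-categories of modules.

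\subsection{Complete modules up to isogeny}\label{S31}
\noindent Let $\Lambda$ be an even periodic commutative ring spectrum. Assume $\pi_0\Lambda$ is regular noetherian of dimension $d<\infty$, and is complete with respect to an element $\xi$. Let $\W$ be the tensor $\infty$-category of $\xi$-complete $\Lambda$-modules, with the completed tensor product $\hotimes$. For a small, full, stable, symmetric monoidal subcategory $\W_0\subseteq\W$, define
$$\J=\Mod_{\one[\xi^{-1}]}(\Ind(\W_0)).$$
There is a symmetric monoidal functor $\W_0\to\J$, which we write $X\mapsto X_\xi$, and
$$\map(X_\xi,Y_\xi)\cong\map(X,Y)[\xi^{-1}].$$
The objects $X_\xi$ are compact generators. They form a stable subcategory, since any map between them comes from $\W_0$ after multiplying by a power of $\xi$. Therefore every compact object of $\J$ is a retract of some $X_\xi$.

\begin{theorem}\label{ThmFred}
Every dualizable object of $\J$ lies in the thick subcategory generated by the unit.
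\end{theorem}

\begin{proof}
We will prove two claims about any dualizable $P\in\J$:
\begin{enumerate}
\item[(a)] $\Gamma(P)$ is a perfect module over $\Gamma(\one)=\Lambda[\xi^{-1}]$;
\item[(b)] if $\Gamma(P)=0$, then $P=0$.
\end{enumerate}
These suffice. By (a), the source of the counit $\Gamma(P)\otimes_{\Gamma(\one)}\one\to P$ lies in the thick subcategory generated by $\one$. The cofiber of the counit is then dualizable and killed by $\Gamma$, so it vanishes by (b).

The unit of $\J$ is compact, so $P$ and $P^\vee$ are compact. Write them as retracts of $X_\xi$ and $Y_\xi$, and let $q$ be the idempotent of $X_\xi$ with image $P$. The duality data of $P$ give maps $\one\to Y_\xi\otimes X_\xi$ and $X_\xi\otimes Y_\xi\to\one$ which exhibit $q$ as trace class. Clearing denominators, we get maps
$$c:\Lambda\to Y\hotimes X,\qquad\epsilon:X\hotimes Y\to\Lambda,$$
whose associated trace class map $f:X\to X$ becomes $\xi^aq$ in $\J$, for some $a\geq 0$. Then $f^2-\xi^af$ is killed by some $\xi^b$. After replacing $c$ by $\xi^bc$ and $a$ by $a+b$, we may assume
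\begin{equation}\label{EqIdem}
f^2=\xi^af.
\end{equation}

Let $\bar{X}=X/\xi^{a+1}$. The tensor product of $\bar{X}$ with any $\Lambda$-module is already complete, so $c$ induces a map $\Lambda\to Y\otimes_\Lambda\bar{X}$ to the uncompleted tensor product. Since $\bar{X}$ is a filtered colimit of perfect $\Lambda$-modules, this map factors through $Y\otimes_\Lambda Z$ for some map $Z\to\bar{X}$ with $Z$ perfect. Hence the composite $X\xrightarrow{f}X\to\bar{X}$ factors as
$$X\to X\otimes_\Lambda Y\otimes_\Lambda Z\xrightarrow{\epsilon}Z\to\bar{X}.$$
Let $M\subseteq\pi_\ast X$ be the image of $f$. As $\pi_\ast\Lambda$ is noetherian, the factorization shows that $M$ has finitely generated image in $\pi_\ast X/\xi^{a+1}\pi_\ast X\subseteq\pi_\ast\bar{X}$. So there is a finitely generated graded submodule $M_0\subseteq M$ with
$$M\subseteq M_0+\xi^{a+1}\pi_\ast X.$$
Now apply $f$, which acts on $M$ as $\xi^a$ by (\ref{EqIdem}). We obtain
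$$\xi^aM\subseteq\xi^aM_0+\xi^{a+1}M.$$
That is, the quotient $Q=\xi^aM/\xi^aM_0$ satisfies $Q=\xi Q$.

Recall that derived $\xi$-complete $\pi_0\Lambda$-modules are closed under kernels, images, and cokernels, and satisfy Nakayama's lemma (\cite{Stacks} Section 091N). In each degree, $\xi^aM$ is the image of an endomorphism of the derived complete module $\pi_\ast X$, and $\xi^aM_0$ is finitely generated. So $Q$ is derived complete in each degree, and therefore $Q=0$. We conclude that $\xi^aM$ is finitely generated.

It follows that $\pi_\ast\Gamma(P)=M[\xi^{-1}]$ is finitely generated over $\pi_\ast\Lambda[\xi^{-1}]$. This graded ring is noetherian of finite global dimension, so $\Gamma(P)$ is perfect, proving (a).

If $\Gamma(P)=0$, then the finitely generated module $\xi^aM$ is killed by a power of $\xi$. So $\xi^rf$ is zero on homotopy groups for some $r$. Since $\pi_\ast\Lambda$ has graded global dimension $d$, any composite of $d+1$ maps of $\Lambda$-modules which vanish on homotopy groups is null (the ghost lemma \cite{Christensen}). Thus $(\xi^rf)^{d+1}=0$. In $\J$ this says that the idempotent $q$ is zero, proving (b).
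\end{proof}

\begin{corollary}\label{CorFred}
Suppose $F\otimes\Lambda[\xi^{-1}]$ is nonzero and $v$ acts invertibly on it. Then the Bousfield localization $\N$ of $\J$ at $F$ is Fredholm of height $h$.
\end{corollary}

\begin{proof}
The localization $\J\to\N$ is a tensor functor. Since $F$ is finite and self-dual, every object $F\otimes Y$ is already local. The $\infty$-category $\N$ is compactly generated by the objects $F\otimes Q$ with $Q$ compact in $\J$ (\cite{HPS} 3.3.5). This gives condition (2). Condition (1) follows from the hypothesis, because $F\otimes\one$ is the image of $F\otimes\Lambda[\xi^{-1}]$ under the fully faithful functor $\Perf(\Lambda[\xi^{-1}])\to\J$.

Let $P\in\N$ be compact and dualizable. Then $P$ and $P^\vee$ lie in the thick subcategory generated by the $F\otimes Q$. So does their tensor product in $\J$, which is therefore also their tensor product in $\N$. The coevaluation of $P$ restricts along $\one_\J\to\one_\N$. The evaluation lifts along the same map, whose cofiber is $F$-acyclic and so receives no nonzero maps from any shift of $F\otimes Q$. The triangle identities can be checked in $\N$, since $P$ and $P^\vee$ are local. Thus $P$ is dualizable in $\J$. By Theorem \ref{ThmFred} it lies in the thick subcategory generated by $\one_\J$, and after localizing, in the one generated by $\one_\N$.
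\end{proof}

\subsection{Fiber functors}\label{S32}
\begin{proposition}\label{PropFiber}
If $\N$ is Fredholm of height $h$, then every dualizable object of $\N$ is cellular, and there is an exact symmetric monoidal functor $\N^\dbl\to\Perf(E_h(L))$ for some algebraically closed field $L$.
\end{proposition}

\begin{proof}
Let $D=\Gamma(\one)$, and let $\Phi:\Mod_D\to\N$ be the tensor functor left adjoint to $\Gamma$. Since $T\otimes-$ is conservative on $\N$, the functor $\Phi$ inverts $T$-equivalences. For the same reason $Z\otimes\one=0$ for any $T$-acyclic spectrum $Z$, so $\Gamma$ takes values in $T$-local modules.

The functor $T\otimes\Gamma(-)\cong F\otimes\Gamma(-)\cong\map(F\otimes\one,-)$ preserves colimits. Hence the unit $N\to\Gamma\Phi N$, which is an equivalence for $N=D$, is a $T$-equivalence for all $N$. It follows that $\Phi$ identifies $T$-local $D$-modules with the cellular objects of $\N$, as tensor $\infty$-categories.

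If $P$ is dualizable, then $F\otimes P$ is compact and dualizable, so it is cellular. The counit $\Phi\Gamma P\to P$ is then an equivalence after tensoring with $F$, so it is an equivalence. Thus $P$ is cellular, and $\N^\dbl$ is the $\infty$-category of dualizable $T$-local $D$-modules.

The ring $D$ is nonzero and $T$-local, so Theorem \ref{ThmNS} provides a map $D\to E=E_h(L)$. Localized base change is a tensor functor to $T$-local $E$-modules, that is, to $I_h$-complete $E$-modules. It remains to recall why a dualizable complete $E$-module $N$ is perfect. The reduction $N/(u_0,\ldots,u_{h-1})$ is compact among complete modules, hence perfect. By derived Nakayama and descending induction on $j$, each $N/(u_0,\ldots,u_{j-1})$ has finitely generated homotopy. Taking $j=0$, and using that $\pi_0E$ is regular, we find that $N$ is perfect.
\end{proof}

\subsection{Modules over ind-dualizable algebras}\label{S33}
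\begin{proposition}\label{PropMod}
Let $\N$ be Fredholm of height $h$, and let $A=\colim A_i$ be a filtered colimit of commutative algebras in $\N$. If each $A_i$ is nonzero and dualizable, then $\Mod_A(\N)$ is Fredholm of height $h$.
\end{proposition}

\begin{proof}
If $A=0$, then by compactness the map $F\otimes\one\to F\otimes A_i$ is null for some $i$. This map is adjoint to the identity of the $A_i$-module $F\otimes A_i$, so $A_i=0$, a contradiction. The rest of conditions (1) and (2) is immediate, as $\Mod_A(\N)$ is compactly generated by the free modules on compact objects.

We turn to (3). For an $A_i$-module $M$, write $M_j=A_j\otimes_{A_i}M$ and $M_\infty=A\otimes_{A_i}M\cong\colim_jM_j$. The map
\begin{equation}\label{EqColim}
\colim_j\map_{A_j}(M_j,N_j)\to\map_A(M_\infty,N_\infty)
\end{equation}
is an equivalence whenever $M$ is compact. It is also an equivalence when $M=A_i$ and $N$ is compact. Indeed, this holds for $N=F\otimes N'$ because $F\otimes\one$ is compact. As $F\otimes-$ is conservative, the modules $F\otimes N'$ with $N'$ compact are compact generators, so they generate all compact modules as a thick subcategory.

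By (\ref{EqColim}), maps and homotopy idempotents between compact modules descend to a finite stage. Homotopy idempotents split in the presence of countable sums. Hence every compact $A$-module is $M_\infty$ for a compact module $M$ over some $A_i$.

Now let $P$ be a compact dualizable $A$-module, and write $P=M_\infty$ and $P^\vee=M'_\infty$ with $M$ and $M'$ compact over $A_i$. The evaluation descends to a finite stage by the first case of (\ref{EqColim}), and the coevaluation by the second. The triangle identities hold at a later stage, again by the first case. So $M_j$ is a dualizable $A_j$-module for all large $j$. It is then dualizable in $\N$, because the internal hom of $\N$ satisfies
$$\hom(M_j,Y)\cong\hom_{A_j}(M_j,A_j^\vee\otimes Y)\cong(M'_j\otimes_{A_j}A_j^\vee)\otimes Y\cong\hom(M_j,\one)\otimes Y.$$
By Proposition \ref{PropFiber}, $M_j$ and $A_j$ are cellular in $\N$. Therefore so are $P$ and $A$, and so is $A^{\otimes r}\otimes P$ for each $r\geq 0$. The bar resolution expresses $P$ as a colimit of the free $A$-modules on these objects, so $P$ is cellular in $\Mod_A(\N)$.
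\end{proof}

\section{Realizations of enriched categories}\label{S4}
\begin{definition}\label{DefReal}
A \emph{realization of height $h$} over a commutative ring spectrum $R$ is a monoidal invariant $\Cat_R\to\N$ whose target is Fredholm of height $h$.
\end{definition}

\noindent The goal of this section is:

\begin{theorem}\label{ThmReal}
If $n\geq 0$ and $T(n)\otimes R\neq 0$, then there is a realization of height $n+1$ over $R$.
\end{theorem}

\noindent In Section \ref{S41} we construct a realization over one ring. Given a map $R\to R'$, a realization over $R'$ always induces one over $R$, by base change. In Section \ref{S42} we show that in two cases we can also go from $R$ to $R'$. Section \ref{S43} puts these together.

\subsection{The Tate construction}\label{S41}
\noindent Fix $n\geq 0$ and an algebraically closed field $k$ of characteristic $p$. Let $E=E_{n+1}(k)$, and let $S^1$ act trivially on the connective cover $e=\tau_{\geq 0}E$. The commutative ring spectrum $e^{tC_p}$ has a residual action of $S^1/C_p\cong S^1$. Define
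$$B=e^{tC_p},\qquad\Lambda=B^{hS^1}.$$
Choose a unit $u\in\pi_2E$ and a complex orientation $x\in\pi_{-2}e^{hS^1}$. Then $s=ux$ is a coordinate on the formal group of $E$, and we use the notation of Remark \ref{RmkLT}. Set
$$\xi=[p](s)/s\in(\pi_0E)[[s]].$$

Since $\pi_\ast e=(\pi_0E)[u]$, the usual calculation of Tate spectra of complex oriented rings gives $\pi_\ast e^{tS^1}=(\pi_0E)[[s]][x^{\pm 1}]$. It also shows that $\pi_\ast e^{tC_p}$ is the quotient by the $p$-series of $x$, which is the nonzerodivisor $x\xi$. As $e$ is bounded below, $\Lambda$ is the $p$-completion of $e^{tS^1}$ (\cite{NS} II.4.2), and the latter is already $p$-complete. Therefore
$$\pi_\ast\Lambda=W(k)[[u_1,\ldots,u_n,s]][x^{\pm 1}],\qquad\pi_\ast B=\pi_\ast\Lambda/(\xi).$$
In particular, $\Lambda$ and $\xi$ satisfy the hypotheses of Section \ref{S31}. Since $x$ is a unit, inverting $s$ is the same as inverting $u$. So $N[s^{-1}]\cong N\otimes_eE$ for any $\Lambda$-module $N$.

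\begin{lemma}\label{LemComplete}
The tensor $\infty$-category $\Mod_B(\Sp^{BS^1})$ is equivalent to the tensor $\infty$-category $\W$ of $\xi$-complete $\Lambda$-modules.
\end{lemma}

\begin{proof}
Let $S^{\mathbb{C}}$ be the sphere of the standard representation. Dualizing the cofiber sequence $S^1_+\to S^0\to S^{\mathbb{C}}$ gives a cofiber sequence of equivariant $B$-modules
$$B\otimes S^{-\mathbb{C}}\to B\to B^{S^1_+}.$$
The homotopy fixed point spectral sequence of the first term is concentrated in even degrees. So its generator lifts to the fixed points, and gives an equivariant equivalence $\Sigma^{-2}B\cong B\otimes S^{-\mathbb{C}}$. Thus $B^{S^1_+}\cong B/t$ for some $t\in\pi_{-2}\Lambda$. Taking fixed points, we see that $t$ generates the kernel of $\pi_\ast\Lambda\to\pi_\ast B$, so $t$ is a unit multiple of $\xi$. We conclude that $B/\xi\cong\Sigma^{-1}B\otimes S^1_+$, which is a compact generator.

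Now consider the tensor functor $B\otimes_\Lambda-:\Mod_\Lambda\to\Mod_B(\Sp^{BS^1})$. It is fully faithful on perfect modules, and it takes $\Lambda/\xi$ to a compact generator. Hence it is an equivalence when restricted to the localizing subcategory generated by $\Lambda/\xi$. The underlying spectrum of $B\otimes_\Lambda N$ is $N/\xi$, so the functor kills the modules on which $\xi$ is invertible. It therefore factors through a symmetric monoidal equivalence from $\W$.
\end{proof}

\begin{proposition}\label{PropB}
There is a realization of height $n+1$ over $B$.
\end{proposition}

\begin{proof}
Example \ref{ExTHH} and Lemma \ref{LemComplete} give a tensor functor $\Mot(B)\to\W$. By Theorem \ref{ThmRigid} and Lemma \ref{LemRigid}(2), there is a tensor functor $\Mot(B)\to\Ind(\W_0)$. With notation as in Section \ref{S31} and $F=F(n+1)$, we get a monoidal invariant
$$\Cat_B\to\Mot(B)\to\Ind(\W_0)\to\J\to\N.$$
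We just need to check the hypotheses of Corollary \ref{CorFred}.

Since $\xi\equiv p$ modulo $s$, the prime $p$ is invertible on $\Lambda[\xi^{-1}]/s$, so this spectrum is $F$-acyclic. Hence
$$F\otimes\Lambda[\xi^{-1}]\cong F\otimes\Lambda[(s\xi)^{-1}]\cong(F\otimes E)\otimes_E\Lambda[(s\xi)^{-1}].$$
The map $v$ is invertible on this spectrum, because it is invertible on $F\otimes E$. The ring $\pi_0\Lambda[(s\xi)^{-1}]$ is flat over the local ring $\pi_0E$. Its reduction modulo $I_{n+1}$ is $k((s))$, because $\xi$ reduces to a unit times $s^{p^{n+1}-1}$. So it is faithfully flat, and the spectrum above is nonzero.
\end{proof}

\subsection{Ascent}\label{S42}
\begin{proposition}\label{PropAsc1}
Let $R\to R'$ be a map of $p$-local commutative ring spectra which is a $T(h-1)\oplus T(h)$-equivalence. If there is a realization of height $h$ over $R$, then there is one over $R'$.
\end{proposition}

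\begin{proof}
Let $H:\Cat_R\to\N$ be a realization. It factors through a tensor functor on $\Mot(R)$, and $T(h)\otimes-$ is conservative on $\N$. So by Proposition \ref{PropPurity}, $H$ inverts all $T(h-1)\oplus T(h)$-equivalences of $R$-algebras.

Restriction of scalars $\Cat_{R'}\to\Cat_R$ is lax symmetric monoidal, and it preserves filtered colimits and exact sequences. We claim that its composite with $H$ is symmetric monoidal. That is, we claim that the maps
$$H(R)\to H(R'),\qquad H(\C\otimes_R\D)\to H(\C\otimes_{R'}\D)$$
are equivalences for $\C,\D\in\Cat_{R'}$. The first is an equivalence by hypothesis. For the second, we may pass to filtered colimits and assume that $\C=\Perf(A)$ and $\D=\Perf(A')$ for $R'$-algebras $A$ and $A'$. The map $A\otimes_RA'\to A\otimes_{R'}A'$ is the geometric realization of the maps of spectra $A\otimes R^{\otimes r}\otimes A'\to A\otimes R'^{\otimes r}\otimes A'$. So it is a $T(h-1)\oplus T(h)$-equivalence, and $H$ inverts it.
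\end{proof}

\begin{proposition}\label{PropAsc2}
Let $R'=\colim R_i$ be a filtered colimit of \'etale $R$-algebras, each free of finite positive rank as an $R$-module. If there is a realization of height $h$ over $R$, then there is one over $R'$.
\end{proposition}

\begin{proof}
Let $H:\Cat_R\to\N$ be a realization, and consider the commutative algebras $A_i=H(R_i)$ and $A=H(R')\cong\colim A_i$. Each $\Perf(R_i)$ is saturated over $R$, so $A_i$ is dualizable.

If $R_i$ has rank $r$, the composite $\Perf(R)\to\Perf(R_i)\to\Perf(R)$ is a sum of $r$ copies of the identity. So multiplication by $r$ on $\one\in\N$ factors through $A_i$. By Proposition \ref{PropFiber}, $\pi_0\Gamma(\one)$ maps to the ring $\pi_0E_h(L)$, in which $r\neq 0$. Hence $A_i\neq 0$, and $\Mod_A(\N)$ is Fredholm of height $h$ by Proposition \ref{PropMod}.

Since $\Cat_{R'}$ is the $\infty$-category of $\Perf(R')$-modules in $\Cat_R$, the functor $H$ induces a lax symmetric monoidal functor $\Cat_{R'}\to\Mod_A(\N)$. This preserves the unit and filtered colimits, and it takes exact sequences to cofiber sequences. It remains to show that $H(\C)\otimes_AH(\D)\to H(\C\otimes_{R'}\D)$ is an equivalence. This map is the filtered colimit of the maps
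$$H(\C)\otimes_{A_i}H(\D)\to H(\C\otimes_{R_i}\D),$$
so we may consider these instead.

As $R_i$ is \'etale, there is a product decomposition $R_i\otimes_RR_i\cong R_i\times S$ whose first projection is the multiplication. The module $\C\otimes_R\D$ decomposes accordingly as $(\C\otimes_{R_i}\D)\times\mathcal{E}$, with $\mathcal{E}\in\Cat_S$. Because $H$ preserves finite products and tensor products over $R$, we get compatible decompositions of algebras and of modules
$$A_i\otimes A_i\cong A_i\times H(S),\qquad H(\C)\otimes H(\D)\cong H(\C\otimes_{R_i}\D)\times H(\mathcal{E}).$$
Now $H(\C)\otimes_{A_i}H(\D)$ is the base change of $H(\C)\otimes H(\D)$ along the projection $A_i\otimes A_i\to A_i$. This is the first factor, as required.
\end{proof}

\subsection{Passage to Lubin-Tate theory}\label{S43}
\noindent We return to the notation of Section \ref{S41}. The next lemma follows \cite{Yuan}.

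\begin{lemma}\label{LemB}
The ring $B$ is $T(n+1)$-acyclic. Its localization $B_1=L_{T(n)}B$ is an even periodic $E$-algebra, and $\pi_0B_1$ is a complete noetherian local ring whose maximal ideal is generated by $I_n$. The residue field contains $\pi_0E/I_n$.
\end{lemma}

\begin{proof}
The cofiber of $e\to E$ is bounded above. So $e\to E$ is a $T(j)$-equivalence for every $j\geq 1$, and the same is true of its base change $B\to B[s^{-1}]$. We saw above that $\xi$ is a unit in $\pi_0\Lambda[s^{-1}]/I_{n+1}$. Hence the $I_{n+1}$-completion of $B[s^{-1}]\cong\Lambda[s^{-1}]/\xi$ vanishes, and $B$ is $T(n+1)$-acyclic.

The ring $\pi_0E/I_n$ is a complete discrete valuation ring with uniformizer $u_n$. Over it we can write $\xi=s^{p^n-1}\eta$, where the series $\eta$ has constant term $u_n$, and reduces modulo $u_n$ to a unit times $s^{p^{n+1}-p^n}$. By Weierstrass preparation, $\eta$ is a unit times an Eisenstein polynomial. So $\mathcal{O}=(\pi_0E/I_n)[[s]]/(\eta)$ is a discrete valuation ring with uniformizer $s$, containing $\pi_0E/I_n$. It follows that
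$$\pi_0B[s^{-1}]/I_n=\mathcal{O}[s^{-1}]$$
is a field in which $u_n\neq 0$. If $n=0$, then $\pi_0B=\mathcal{O}$, and $B\to B[s^{-1}]$ is also a $T(0)$-equivalence.

In all cases, Remark \ref{RmkLT} now gives $B_1\cong B[(su_n)^{-1}]^\wedge_{I_n}$. The homotopy groups of $B[(su_n)^{-1}]$ are noetherian, so those of $B_1$ are their ordinary completions at the maximal ideal generated by $I_n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmReal}]
By Theorem \ref{ThmNS}, there is a map $R\to E_n(L)$. If $n\geq 1$, take $k=L$. If $n=0$, take $k$ to be any algebraically closed field of characteristic $p$ with $|k|\geq|L|$. Form $B$ using this field, and consider the maps
$$B\to B_1\to B_2\to B_3$$
defined as follows. The ring $B_1$ is that of Lemma \ref{LemB}. Since $\pi_0B_1$ is complete local, its strict henselization is a filtered colimit of finite free \'etale algebras. This diagram lifts to \'etale $B_1$-algebras (HA 7.5.0.6), and $B_2$ is the colimit. Finally, $B_3=L_{T(n)}B_2$.

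All of these rings are $B$-algebras, so they are $p$-local and $T(n+1)$-acyclic. Thus the first and third maps are $T(n)\oplus T(n+1)$-equivalences. There is a realization of height $n+1$ over $B$ by Proposition \ref{PropB}. Applying Propositions \ref{PropAsc1}, \ref{PropAsc2}, and \ref{PropAsc1} in turn, we obtain one over $B_3$. It now suffices to find a map $E_n(L)\to B_3$, since we can then use base change along $R\to E_n(L)\to B_3$.

The ring $\pi_0B_2$ is noetherian and local, with maximal ideal generated by $I_n$, and $u_n$ is a unit in it. By Remark \ref{RmkLT}, $B_3$ is even periodic and $\pi_0B_3$ is the completion of $\pi_0B_2$. So $\Omega=\pi_0B_3/I_n$ is a separably closed field containing $\pi_0E/I_n$.

If $n\geq 1$, then $\Omega$ contains $L$, and Theorem \ref{ThmLT} provides the map. If $n=0$, then $\Omega=\pi_0B_3$ is an algebraically closed field containing $W(k)$. It is uncountable and at least as large as $L$, so there is an embedding $L\subseteq\Omega$. The field $L$ is ind-\'etale over a polynomial $\mathbb{Q}$-algebra, and rational polynomial algebras on even generators are free commutative algebras. So the embedding lifts to a map $L\to B_3$, and a unit of degree $2$ extends this to $E_0(L)\to B_3$.
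\end{proof}

\section{Redshift for secondary $K$-theory}\label{S5}
\noindent We can now prove the results of the introduction, beginning with the main theorem.

\begin{reptheorem}{ThmMain}
If a 2-ring $\V$ has a fiber functor of height $n\geq 0$, then $\Mot(\V)^\dbl$ has a fiber functor of height $n+1$.
\end{reptheorem}

\begin{proof}
Let $\V\to\Perf(E_n(k))$ be a fiber functor. By Theorem \ref{ThmReal}, there is a realization $\Cat_{E_n(k)}\to\N$ of height $n+1$. By base change and Theorem \ref{ThmMot}, it induces a tensor functor $\Mot(\V)\to\N$. Restrict to dualizable objects, and compose with the functor $\N^\dbl\to\Perf(E_{n+1}(L))$ of Proposition \ref{PropFiber}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIter}]
The unit of $\V_{m+1}$ has endomorphism ring $K(\V_m)=K^{[m]}(\V)$. By Corollary \ref{CorUpper} and induction, this ring has height at most $n+m$. By Theorem \ref{ThmMain} and induction, $\V_{m+1}$ has a fiber functor of height $n+m$. On endomorphisms of the unit, it gives a map of commutative ring spectra
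$$K^{[m]}(\V)\to E_{n+m}(L).$$
The target is not $T(n+m)$-acyclic, so neither is the source.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDouble}]
By Theorem \ref{ThmNS}, $\Perf(R)$ has a fiber functor of height $n$. The last proof, with $m=2$, therefore gives maps of commutative ring spectra
$$K^{(2)}(R)\to\KK^{(2)}(R)=K(\Mot^{\mathrm{sat}}(R))\to K(\Mot(R)^\dbl)\to E_{n+2}(L).$$
So none of these rings is $T(n+2)$-acyclic. On the other hand, the unit of the 2-ring $\Mot^{\mathrm{sat}}(R)$ has endomorphism ring $K(R)$. Two applications of Corollary \ref{CorUpper} show that $\KK^{(2)}(R)$ has height at most $n+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorKunneth}]
Theorems \ref{ThmNS} and \ref{ThmMain} give a fiber functor $\omega:\Mot(R)^\dbl\to\Perf(E_{n+1}(L))$. Saturated categories have dualizable motives, so $\omega U$ is the required functor.

Now let $R=\mathbb{C}$. The functor $\omega$ induces a lax symmetric monoidal transformation $\Gamma(M)\to\omega(M)$ with $T(1)$-local target, and hence another such transformation
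$$L_{T(1)}\Gamma(M)\otimes_{L_{T(1)}K(\mathbb{C})}E_1(L)\to\omega(M).$$
Restrict it to the full subcategory of motives of smooth projective varieties $X$, which is closed under tensor products and duals. By Thomason's theorem \cite{Thomason}, $L_{T(1)}K(X)$ is the $p$-complete topological $K$-theory of the finite complex $X(\mathbb{C})$. So on this subcategory the source is symmetric monoidal, with values $E_1(L)^{X(\mathbb{C})}$. A monoidal transformation between symmetric monoidal functors is invertible on dualizable objects, which completes the proof.
\end{proof}

\end{document}
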